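# Tangent maps, secant defects and twisted symmetric differentials of subvarieties of $\mathbb P^N$

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper studies the tangent map of a smooth subvariety $X\subset\mathbb P^N$ and the spaces $H^0(X,S^m[\Omega^1_X(1)])$ of twisted symmetric differentials that it controls. Throughout, $X$ is complex, irreducible and nondegenerate, of dimension $n$ and codimension $c=N-n\ge1$. The main result extends the known theory from the range $n>\frac23(N-1)$ to the range
$$n\ \ge\ \frac N2+5\sqrt c .$$
The coefficient $\frac12$ is optimal. Zak's theorem on linear normality extends to the same range.

Schneider [Sc92] showed that $H^0(X,S^m\Omega^1_X(k))=0$ if $n>N/2$ and $k<m$. Bogomolov and De Oliveira [BoDeO06] treated the case $k=m$. For $n>\frac23(N-1)$, $n\geq2$, they proved that the tangent map is surjective with connected fibers. They deduced that twisted symmetric differentials come from polynomials, and vanish when an iterated tangent trisecant variety fills $\mathbb P^N$. De Oliveira and Langdon [DeOLa19] identified the algebra of these differentials with the symmetric algebra on the quadrics through $X$, in codimension two and for complete intersections in that range. Etesse [Et22] reached all complete intersections with $n>N/2$.

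For arbitrary $X$, the ratio $\frac23$ comes from theorems of Zak [Za93] and of Lopez and Ran [LoRa03]. In terms of the secant defect $\delta=2n+1-\dim \mathrm{Sec}(X)$, Zak's theorem says that $\delta\le n/2$ if $\mathrm{Sec}(X)\ne\mathbb P^N$. Lazarsfeld and Van de Ven [LaVdV84] asked whether $\delta$ is in fact bounded; the known examples have $\delta\le8$. When the entry loci are unions of quadrics, Russo [Ru09] obtained a logarithmic bound. Without such a hypothesis, the best earlier bound we know is $\delta\le(n-1)/2$ for $n\ge17$ [Na23].

Theorem A shows that the tangent map is surjective and connected in the range displayed above, and gives $\delta<1+10\sqrt n$ whenever $\mathrm{Sec}(X)\neq\mathbb P^N$. This range is wider than the earlier one for every $c\ge104$. Theorem B then identifies the twisted symmetric differentials with the forms of degree $2k$ that vanish to order $k$ along $X$.

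The proof of theorem A constructs, on a fiber of the tangent map, a bundle $E$ with $E\cong E^*(-1)$ and $\mathrm{ch}(E\oplus E^*)$ constant. The first relation is modelled on Ein's work on dual varieties [Ei86]. For quadratic entry loci the resulting $K$-theoretic identity is due to Nash [Na14]. Related arguments are the Chern class computations of [FuRo81] and the Clifford modules of [La96]. What is new here is that $E$ exists with no hypothesis on the entry loci, also when the tangent map is surjective but disconnected. The divisibility arguments on a quadric are then replaced by the positivity of Chern classes.

Section 2 concerns quadrics. Theorem C shows that for every $X$ with $n>(7N-3)/10$ the algebra of twisted symmetric differentials is freely generated by the quadrics through $X$. Theorem D shows that the result for complete intersections does not extend to all $X$ with $n>N/2$, even to projectively normal ones.

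Two questions are not settled here. The first is whether $5\sqrt c$ can be replaced by a constant. The second is whether quadrics generate the algebra in the whole range $n>\frac23(N-1)$, $n\ge2$.

## 1. The tangent map and symmetric differentials on subvarieties of $\mathbb P^N$

### 1.1 Preliminaries

Let $V=\mathbb C^{N+1}$ and let $\hat X\subset V$ be the cone over $X$. The tangent spaces $T_x\subset V$ at the points $x\in\hat X\setminus0$ form a vector bundle $\mathcal T$ on $X$, and
$$\Omega^1_X(1)=(\mathcal T/\mathcal O_X(-1))^*.$$
The *tangent map* is the projectivization of the natural map from the total space of $\mathcal T$ to $V$.

For a linear form $H\ne0$ on $V$ put
$$\Gamma_H=\{0\}\cup\{x\in\hat X\setminus0: H(T_x)=0\}.$$
Zak's theorem on tangencies [Za93, I.1.8] states that $\dim\Gamma_H\le c$.

For $r=1,2$ let $Z_r$ be the normalization of the closure of
$$\{([x:t],v_1,\dots,v_r):\ t\ne0,\ \ x,\ x+tv_1,\dots,x+tv_r\in\hat X\}\subset\mathbb P^{N+1}\times V^r .$$
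The projection $\psi:Z_r\to V^r$ is a projective morphism. Put $D_r=\{t=0\}$. Setting $t=1$ identifies $Z_r\setminus D_r$ with the normalization of $\hat X^{r+1}$, and there
$$\psi(x_0,\dots,x_r)=(x_1-x_0,\dots,x_r-x_0).$$

Near $D_r$ we regard $x$ and $t$ as functions, that is, we compute on the corresponding $\mathbb C^*$-bundle. Locally $\hat X\setminus 0$ is the graph of a holomorphic map $G$, and the conditions above become
$$x=(a,G(a)),\qquad v_i=\Big(\alpha_i,\ \frac{G(a+t\alpha_i)-G(a)}t\Big).$$
These formulas are holomorphic at $t=0$. So $Z_r$ is smooth along $D_r$, and $D_r$ is a reduced divisor, equal to the total space of $\mathcal T^{\oplus r}$. For any local chart $\chi$ of $\hat X\setminus0$, the functions
$$\chi(x),\qquad \frac{\chi(x+tv_i)-\chi(x)}t,\qquad t \tag{1.1.1}$$
are local coordinates. The formulas also show that the class of $v_i$ in $V/T_x$ is divisible by $t$, and that on $D_r$ the quotient is quadratic in $v_i$.

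Let
$$Z_r\xrightarrow{\ \sigma\ }S\xrightarrow{\ \kappa\ }V^r$$
be the Stein factorization of $\psi$, and put
$$d=\dim Z_r-\dim S-1\ \ge\ n-rc .$$
For $r=1$ we have $d=\delta-1$. Every component of a fiber of $\sigma$ has dimension at least $d+1$, and $D_r$ is relatively ample. Hence, if $d\ge0$, every fiber meets $D_r$ in dimension at least $d$. In particular $\sigma(D_r)=S$.

We say that $X$ has *property $(C_r)$* if $\kappa$ is an isomorphism. In that case every regular function on $Z_r$ is a polynomial in $v_1,\dots,v_r$.

**Lemma 1.1.** *Let $n>c$. Then $(C_1)$ holds if and only if the tangent map is surjective with connected fibers. In that case $H^0(X,S^m\mathcal T^*)=S^mV^*$ for all $m$.*

*Proof.* Assume $(C_1)$. A general fiber of $\psi$ is normal and connected, hence irreducible, of dimension $n-c+1\ge2$. Its ample divisor $t=0$ is therefore connected. So the Stein factorization of $D_1\to V$ is trivial, which gives both assertions. The converse follows from $\sigma(D_1)=S$. ∎

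The next lemma treats together the two ways in which $(C_r)$ can fail.

**Lemma 1.2.** *Suppose that $d\ge0$ and that $(C_r)$ fails. Then there are a linear form $H\neq0$ on $V^r$, a smooth point $o\in S$, holomorphic germs $y_1,\dots,y_l,s$ vanishing at $o$, and an integer $\nu\ge2$ with the following properties. Put*
$$\phi=H\circ\psi,\qquad \Phi=\{y_1=\dots=y_l=s=0\},\qquad R=\sigma^{-1}(o)\cap D_r .$$

*a) $H\circ\kappa=y_1^2+\dots+y_l^2+s^\nu$, and the germs $y_i$ and $s^\nu$ are pulled back from $V^r$.*

*b) Every critical point of $\phi|_{D_r}$ close to $R$ lies over $\Phi$, and the Hessian of $\phi$ at such a point has rank at least $l$.*

*c) $\kappa$ embeds $\Phi$ in $V^r$, and every fiber of $\sigma$ over $\Phi$ meets $Z_r\setminus D_r$.*

*Proof.* If $\psi$ is not surjective, put $\tilde B=S$. If $\psi$ is surjective, then $\deg\kappa>1$. By purity of the branch locus and the simple connectedness of $V^r$, the map $\kappa$ is then ramified along a prime divisor $\tilde B$, with index $\nu\ge2$.

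In both cases $B=\kappa(\tilde B)$ is a proper subvariety of $V^r$. It is a cone, because the construction is equivariant under scaling. Let $(u,H)$ be a general point of the conormal bundle of $B_{\rm reg}$, and let $o\in\tilde B$ lie over $u$. Then $S$ and $\tilde B$ are smooth at $o$, and $\kappa$ identifies the germs $(\tilde B,o)$ and $(B,u)$.

a) The critical scheme of $H|_{B_{\rm reg}}$ is the fiber over $H$ of the projection from the conormal bundle to $(V^r)^*$. It is smooth, by generic smoothness. The Morse–Bott lemma gives $H|_B=y_1^2+\dots+y_l^2$, where the $y_i$ are part of a coordinate system at $u$. Extend them to germs on $V^r$.

In the first case take $s=0$ and $\nu=2$. In the second case $H-\sum y_i^2$ vanishes on $B$ and has nonzero differential at $u$, so it is a local equation of $B$. Its pullback is $s^\nu$ for a local equation $s$ of $\tilde B$. In both cases $\kappa$ identifies $\Phi$ with the critical locus of $H|_B$ near $u$.

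b) Near $u$, all critical values of $\psi|_{D_r}$ lie in $B$. This is trivial in the first case. In the second, the critical values form a proper closed subset of $V^r$, and $u$ is a general point of the hypersurface $B$.

Stratify $D_r\cap\psi^{-1}(B)$ by smooth locally closed subvarieties. By generic smoothness, over a neighbourhood of $u$ each stratum is submersive over $B$.

Let $z$ be a critical point of $\phi|_{D_r}$ close to $R$. It is critical for $\psi|_{D_r}$, so it lies on one of the strata. On this stratum $\phi=\sum y_i^2$, and the $dy_i$ are independent. This proves b).

c) Only the last assertion remains, and it is clear in the first case. In the second, some divisor of $Z_r$ maps onto $\tilde B$. It is different from $D_r$ because $\sigma(D_r)=S$. The assertion follows since $o$ is general in $\tilde B$. ∎

### 1.2 Surjectivity and connectedness of the tangent map

The next proposition is the geometric part of the proof of theorem A. Its main point is that a certain Hessian has the same rank at *every* point of the projective variety $R$.

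**Proposition 1.3.** *Let $r=1$. Suppose that $d\ge0$ and that $(C_1)$ fails. Then there are a closed subvariety $R\subset X$ of dimension at least $d$ and a vector bundle $E$ on $R$ of rank $\rho$, with $1\le\rho\le n-d$, such that $E^*$ is globally generated and*
$$E\cong E^*(-1),\qquad \mathrm{ch}(E)+\mathrm{ch}(E^*)=2\rho\quad\text{in }H^*(R,\mathbb Q).$$

*Proof.* Apply lemma 1.2 and give $R$ its reduced structure. Since $v$ is constant on $R$, the projection $D_1\to X$ embeds $R$ in $X$. By a), every point of $R$ is critical for $\phi=H(v)$.

Fix $z\in R$, lying over $x\in\hat X\setminus0$. Differentiating along the fiber of $D_1\to X$ gives $H(T_x)=0$. So $h=H|_{\hat X}$ has a critical point at $x$. By the splitting lemma there is a chart $(a,b)$ centered at $x$ in which
$$h=a_1^2+\dots+a_\rho^2+h_0(b),\qquad \operatorname{ord}h_0\ge3 .$$
For the moment $\rho$ may depend on $z$. Let $(a,b,\alpha,\beta,t)$ be the coordinates (1.1.1). Since $H(v)=(h(x+tv)-h(x))/t$, we have
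$$\phi=\sum_{i=1}^\rho\alpha_i(2a_i+t\alpha_i)+\phi_0,\qquad \phi_0=\frac{h_0(b+t\beta)-h_0(b)}t. \tag{1.2.1}$$
If $2a_i+t\alpha_i$ is used as a coordinate in place of $a_i$, the sum is a nondegenerate quadratic form in $2\rho$ variables that do not occur in $\phi_0$. At $z$ all coordinates other than $\beta$ vanish.

*Step 1: $h_0=0$.* Suppose not, and let $h_k$ be the initial form of $h_0$, of degree $k\ge3$. All points $z'=(0,0,0,\beta,0)$ are critical for $\phi$. Choose one close to $z$ with $h_k(\beta)\ne0$. By b), the functions $y_1,\dots,y_l,s$ vanish at $z'$.

First let $k\ge4$. The initial form of $\phi_0$ at $z'$ is
$$\theta(b,t)=\frac{h_k(b+t\beta)-h_k(b)}t,$$
of degree $k-1\ge3$. So the Hessian of $\phi$ at $z'$ has rank $2\rho$, and b) gives $l\le2\rho$.

By a), the critical locus of $\phi$ contains the common zeros of $y_1,\dots,y_l,s$. It therefore has codimension at most $l+1\le2\rho+1$ at $z'$. By (1.2.1), the critical locus of $\phi_0$ contains a hypersurface germ. Thus $\phi_0$ is divisible by the square of a nonunit, and $\theta$ by the square of a nonconstant form. This is impossible, because
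$$\theta(\lambda\beta,t)=h_k(\beta)\,\frac{(\lambda+t)^k-\lambda^k}{t}$$
is a nonzero binary form with distinct linear factors.

Now let $k=3$. The involution $\iota(x,t,v)=(x+tv,-t,v)$ fixes $D_1$ pointwise. It preserves $v$, hence the $y_i$ and $s^\nu$. So it multiplies $s$ by a root of unity. If $s\neq0$, then $s$ does not vanish identically on $D_1$ near $z$, because $D_1$ is irreducible and dominates $S$. Therefore $\iota$ preserves $s$.

The arc $\gamma(t)=(0,-t\beta/2,0,\beta,t)$ passes through $z'$ and satisfies $\iota(\gamma(t))=\gamma(-t)$. Along it the $y_i$ and $s$ are even functions of $t$ that vanish at $0$. By a), $\phi(\gamma(t))=O(t^4)$. But (1.2.1) gives
$$\phi(\gamma(t))=\tfrac14h_3(\beta)\,t^2+O(t^3),$$
a contradiction. This completes step 1.

*Step 2: the bundle.* Let $W$ be the quotient of $T_oS$ by the radical of the Hessian of $H\circ\kappa$. It is a nondegenerate quadratic space, and $\dim W\le l+1$ by a).

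The Hessian of $\phi$ at $z$ is pulled back from $W$. By step 1 it is, up to a scalar, the form $\sum a_i\alpha_i$. Using b) we get
$$l\le2\rho\le\dim W\le l+1.$$
So $\rho$ is independent of $z$, and $\dim W$ is $2\rho$ or $2\rho+1$.

The tangent spaces to the fibers of $D_1\to X$ form the bundle $\mathcal T$. Hence $d\sigma$ induces a map
$$\mathcal T|_R\to W\otimes\mathcal O_R.$$
At $z$ its source is spanned by the vectors $\partial/\partial\alpha_i$ and $\partial/\partial\beta_j$. Its image is therefore isotropic, and has dimension at most $\rho$. Its kernel lies in the span of the $\partial/\partial\beta_j$. This span has codimension $\rho$ in $T_x$ and is the radical of the Hessian $q_x$ of $h$. Consequently the image is an isotropic subbundle $E\subset W\otimes\mathcal O_R$ of rank $\rho$, with fibers $T_x/\operatorname{rad}q_x$.

The form $q_x$ is homogeneous of degree $-1$ in $x$, so it gives $E\cong E^*(-1)$. The bundle $E^*=(W\otimes\mathcal O_R)/E^\perp$ is globally generated. The quotient $E^\perp/E$ is either zero or a line bundle with trivial square. This gives the identity of Chern characters.

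Finally $\rho\ge1$, because $X$ is nondegenerate. The cone over $R$ lies locally in the critical locus $\{a=0\}$ of $h$, so $d+1\le n+1-\rho$. ∎

The two relations determine the Chern character of $E$. Its coefficients are essentially Bernoulli numbers, and they grow too fast for a globally generated bundle of small rank.

**Lemma 1.4.** *Let $R$ be a projective variety of dimension $d$ and let $\eta$ be an ample class on it. Let $F$ be a globally generated bundle of rank $\rho\ge1$ with $(1+e^{-\eta})\,\mathrm{ch}(F)=2\rho$. Then $d<10\sqrt\rho$.*

*Proof.* We have $\mathrm{ch}(F)=\rho(1+\tanh(\eta/2))$. Write this power series as $\rho+\sum_{j\ge1} p_j\eta^j/j!$. The expansion
$$\tanh(\eta/2)=\sum_{i=1,3,5,\dots}\frac{4\eta}{\eta^2+i^2\pi^2}$$
shows that $p_j=0$ for even $j$, and that for odd $j$
$$|p_j|=\frac{4\rho\, j!}{\pi^{j+1}}\big(1+3^{-j-1}+5^{-j-1}+\cdots\big). \tag{1.2.2}$$
In particular $p_1=\rho/2$ and $|p_3|=\rho/4$. By Newton's identities, $c_i(F)=\gamma_i\eta^i$, where
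$$C(t)=\sum_i\gamma_it^i=\exp\Big(\sum_{j\text{ odd}}\frac{p_jt^j}{j}\Big).$$
It follows that
$$C(t)C(-t)=1,\qquad \sum_j p_jt^j=t\,C'(t)\,C(-t). \tag{1.2.3}$$

Suppose $d\ge2\rho$. Then $\gamma_i=0$ for $\rho<i\le2\rho$. So the polynomial $\sum_{i\le\rho}\gamma_it^i$ satisfies the first identity in (1.2.3) exactly, and must be constant. This contradicts $\gamma_1=\rho/2$. Hence $d<2\rho$, which proves the lemma for $\rho\le25$.

Assume from now on that $\mu=\sqrt\rho>5$ and that $d\ge10\mu$.

Schur polynomials in the Chern classes of a globally generated bundle are represented by nonnegative cycles [Fu98, Example 12.1.7]. By Pieri's rule, $c_ic_k-c_{i+k}$ is a sum of Schur polynomials. Intersecting with powers of $\eta$ gives
$$0\le\gamma_{i+k}\le\gamma_i\gamma_k\qquad(i+k\le d). \tag{1.2.4}$$

Put $k=\lceil2\mu\rceil$, and let $0<t\le\pi/(2\mu)$. For odd $j$ put $w_j=|p_j|t^j/j$. By (1.2.2),
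$$w_{j+2}/w_j\le j(j+1)t^2/\pi^2\le1\qquad\text{if }j+2\le k.$$
There are fewer than $\mu$ odd integers in $[3,k]$. So for $i\le k$,
$$\gamma_it^i\le\exp(w_1+\mu w_3)=\exp\Big(\frac{\mu^2t}2+\frac{(\mu t)^3}{12}\Big).$$
Taking $t=\pi/(2\mu)$ and using $\mu>5$, we get
$$\gamma_k\le\mu^k\Big(\frac2\pi\Big)^{2\mu}\exp\Big(\frac{\pi\mu}4+\frac{\pi^3}{96}\Big)\le\mu^k .$$
Taking $t=1/\mu$, we get $\gamma_i\le e^{\mu/2+1/12}\mu^i$ for $i\le k$. By (1.2.4), this last bound holds for all $i\le d$. The second identity in (1.2.3) now gives
$$|p_j|\le\frac{j(j+1)}2\,e^{\mu+1/6}\mu^j\qquad(j\le d). \tag{1.2.5}$$

Choose an odd $j\le d$ with $10\mu-1\le j<10\mu+1$. Then $j\ge9.8\mu>49$ and $j(j+1)/2\le54\rho$. Formula (1.2.2) and the inequality $j!\ge\sqrt{2\pi j}\,(j/e)^j$ give
$$|p_j|\ge22\rho\,\Big(\frac j{\pi e}\Big)^j.$$
Comparing with (1.2.5), we find
$$e^{1.3\mu}\le\Big(\frac{9.8}{\pi e}\Big)^{9.8\mu}\le\Big(\frac j{\pi e\mu}\Big)^j\le3e^\mu .$$
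This is false for $\mu>5$. ∎

**Theorem A.** *Let $X\subset\mathbb P^N$ be smooth and nondegenerate, with secant defect $\delta$. If*
$$\delta-1\ge10\sqrt{n-\delta+1},$$
*then the tangent map is surjective onto $\mathbb P^N$ with connected fibers. In particular this holds if $n\ge\frac N2+5\sqrt c$.*

*Proof.* Here $d=\delta-1$, and the hypothesis forces $d>0$. If $(C_1)$ failed, proposition 1.3 and lemma 1.4, applied to $F=E^*$, would give
$$d<10\sqrt\rho\le10\sqrt{n-d},$$
contrary to the hypothesis. So $(C_1)$ holds. Then $n-c=d>0$, and lemma 1.1 applies.

If $n\ge N/2+5\sqrt c$, then $d\ge n-c\ge10\sqrt c\ge10\sqrt{n-d}$. ∎

**Corollary 1.5.** *If $\mathrm{Sec}(X)\ne\mathbb P^N$, then $\delta<1+10\sqrt n$. If $n\ge\frac N2+5\sqrt c$, then $X$ is linearly normal.*

*Proof.* The first statement follows because the image of the tangent map lies in $\mathrm{Sec}(X)$.

If $X$ is not linearly normal, it is an isomorphic projection of a nondegenerate $X'\subset\mathbb P^{N+1}$ with $\dim\mathrm{Sec}(X')\le N$. Then $\delta(X')-1\ge n-c\geq 10\sqrt c$, and theorem A applied to $X'$ gives a contradiction. ∎

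**Remark.** For $n<N/2$ the tangent map cannot be surjective, so the coefficient $\frac12$ is optimal. Some error term is needed: the $16$-dimensional Severi variety projects isomorphically from $\mathbb P^{26}$ to $\mathbb P^{25}$.

### 1.3 Twisted symmetric differentials

Let $\mathcal I$ be the ideal sheaf of $X$.

**Lemma 1.6.** *Let $Y\subset V$ be a closed algebraic subset with $\hat X+Y$ dense in $V$. Let $P$ be a form such that $P(x+\lambda y)=O(\lambda^k)$ for all $x\in\hat X$ and $y\in Y$. Then $P$ vanishes to order at least $k$ along $X$.*

*Proof.* Suppose that $P$ has order $i<k$ along $X$. The coefficient of $\lambda^i$ in $P(x+\lambda w)$ is a polynomial in $w\in V/T_x$. It is nonzero for general $x$, and it vanishes on $Y$.

For some component $Y'$ of $Y$, the sum map $\hat X\times Y'\to V$ is dominant. So $T_x+T_yY'=V$ for general $(x,y)$. Hence $Y'$ dominates $V/T_x$, a contradiction. ∎

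**Theorem B.** *Suppose that $n>N/2$ and that the tangent map is surjective with connected fibers, as is the case when $n\ge\frac N2+5\sqrt c$. Then $H^0(X,S^m[\Omega^1_X(1)])=0$ for odd $m$, and restriction to the tangent spaces gives*
$$H^0(\mathbb P^N,\mathcal I^k(2k))\ \cong\ H^0(X,S^{2k}[\Omega^1_X(1)]).$$

*Proof.* By lemma 1.1, the twisted symmetric differentials of order $m$ are the forms $P\in S^mV^*$ with
$$dP_v(x)=0\qquad\text{for all }x\in\hat X\setminus0,\ v\in T_x. \tag{1.3.1}$$
This is the description in [BoDeO06, proposition 1.5].

Let $P\in H^0(\mathcal I^k(2k))$ and $x,y\in\hat X$. On the span of $x$ and $y$, the form $P$ vanishes to order $k$ at both points. Therefore
$$P(y+\lambda x)=\lambda^kP(x+y). \tag{1.3.2}$$
Differentiating at $\lambda=-1$ shows that $dP_v(x)=-k\,t\,P(v)$ on $Z_1$. Setting $t=0$ gives (1.3.1). This direction holds for every smooth $X$.

Conversely, suppose that $P$ satisfies (1.3.1). Then $dP_v(x)/t$ is a regular function on $Z_1$. By $(C_1)$ it is a polynomial $g(v)$. Evaluating at the points $(x,y)$ and $(-y,-x)$ of $\hat X^2$ gives
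$$g(y-x)=dP_{y-x}(x)=-dP_{y-x}(y).$$
By Euler's formula, $2g=-mP$. Replacing $x$ by $-\lambda x$, we obtain
$$\lambda\frac d{d\lambda}P(y+\lambda x)=\frac m2\,P(y+\lambda x).$$
If $m$ is odd, the polynomial $P(y+\lambda x)$ must vanish, and so $P=0$ because $\hat X+\hat X$ is dense in $V$. If $m=2k$, we obtain (1.3.2), and lemma 1.6 applies with $Y=\hat X$. ∎

In particular the vanishing theorem [BoDeO06, theorem C] extends to the new range. For $Y\subset\mathbb P^N$, let $C_XY$ be the closure of the union of the lines that are tangent to $X$ at a point $x$ and meet $Y$ away from $x$. Let $C^j_X$ denote the $j$-th iterate of this operation.

**Corollary 1.7.** *Let $n\ge\frac N2+5\sqrt c$. Suppose that the trisecant lines of $X$ fill $\mathbb P^N$, or that $C_X^jX=\mathbb P^N$ for some $j$. Then $H^0(X,S^m[\Omega^1_X(1)])=0$ for all $m>0$.*

*Proof.* Let $P\in H^0(\mathcal I^k(2k))$ with $k>0$. On a trisecant line $P$ has at least $3k$ zeros, so it vanishes on the line. By (1.3.1), if $P$ vanishes on $Y$ then it vanishes on $C_XY$. Under either hypothesis $P=0$. ∎

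## 2. Twisted symmetric differentials and quadrics

### 2.1 Generation by quadrics

To pass from forms of high multiplicity to quadrics we use triples of points of $X$.

**Proposition 2.1.** *Suppose that $n\ge2c$ and that no hyperplane is tangent to $X$ along a subvariety of dimension at least $n-\frac43c$. Then $(C_2)$ holds.*

*Proof.* Let $g$ be the largest dimension of a cone $\Gamma_H$. By hypothesis
$$3g<3n-4c+3. \tag{2.1.1}$$
Suppose that $(C_2)$ fails. Since $d\ge n-2c\geq0$, we may use lemma 1.2 and the notation of its proof.

Write $H=(H_1,H_2)$ and put $H_0=-H_1-H_2$. On $Z_2\setminus D_2$ we have $\phi=\sum_{i=0}^2H_i(x_i)$. The differential of $H\circ\kappa$ vanishes along $\Phi$. So at all points of $Z_2\setminus D_2$ over $\Phi$, we have $x_i\in\Gamma_{H_i}$ whenever $H_i\ne0$. By c), the preimage in $Z_2\setminus D_2$ of a submanifold $\Phi'\subset\Phi$ has dimension at least $\dim\Phi'+d+1$.

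Suppose first that some $H_i$ is zero. The argument is symmetric in the three points, so let $H_2=0$. Since $H$ is a general conormal vector of $B$, all conormal vectors annihilate $0\times V$. Thus $B$ is invariant under translation by $0\times V$, and $\kappa(\Phi)$ contains the germ of $u+(0\times V)$. Over this germ, $x_0\in\Gamma_{H_0}$ and $x_1-x_0$ is constant. Hence
$$g+n+1\ge (N+1)+d+1.$$
This gives $g\ge n-c+1$, contrary to (2.1.1).

So all the $H_i$ are nonzero, and
$$3g\ge\dim\Phi+d+1. \tag{2.1.2}$$
Let $\hat R\subset\hat X$ be the cone over $R$. Choose a smooth point $x\neq0$ of $\hat R$ at which its dimension is at least $d+1$. Both $H_1|_{\hat X}$ and $H_2|_{\hat X}$ are critical along $\hat R$. So their Hessians $q_1,q_2$ at $x$ contain $T_x\hat R$ in their radicals.

A point $(x,v_1,v_2)$ of $D_2$ is critical for $\phi|_{D_2}$ exactly when
$$q_1(v_1,\cdot)+q_2(v_2,\cdot)=0.$$
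These are at most $n-d$ independent linear conditions on $T_x\oplus T_x$, and $u$ satisfies them. By b), the solutions near $u$ lie in $\kappa(\Phi)$. Hence $\dim\Phi\ge n+d+2$.

Now (2.1.2) gives $3g\ge n+2d+3\ge3n-4c+3$, contrary to (2.1.1). ∎

**Theorem C.** *Suppose that $n>(7N-3)/10$, or more generally that $X$ satisfies the hypotheses of proposition 2.1. Then the natural map*
$$\mathrm{Sym}^\bullet H^0(\mathbb P^N,\mathcal I(2))\longrightarrow\bigoplus_{m\ge0}H^0(X,S^m[\Omega^1_X(1)])$$
*is an isomorphism. In particular $X$ has a nonzero twisted symmetric differential of positive order if and only if it lies on a quadric.*

*Proof.* The inequality $n>(7N-3)/10$ is equivalent to $c-1<n-\frac43c$, and it implies $n\ge2c$. By the theorem on tangencies, proposition 2.1 then applies. So in either case $(C_2)$ holds.

Property $(C_r)$ says that $\psi$ is dominant and that $\mathbb C(V^r)$ is algebraically closed in $\mathbb C(\hat X^{r+1})$. Hence $(C_2)$ implies $(C_1)$, and theorem B applies. It remains to show that a basis $Q_1,\dots,Q_q$ of $H^0(\mathcal I(2))$ freely generates $\bigoplus_kH^0(\mathcal I^k(2k))$.

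*Generation.* Let $P\in H^0(\mathcal I^k(2k))$ with $k\ge1$. Let $P_x(w_1,\dots,w_k)$ be the symmetric multilinear form such that $P_x(w,\dots,w)$ is the coefficient of $\lambda^k$ in $P(x+\lambda w)$. It has degree $k$ in $x$. For $x\in\hat X\setminus0$ it is a form on $V/T_x$.

On $Z_2$ the classes of $v_1$ and $v_2$ in $V/T_x$ are divisible by $t$. Therefore
$$\tau=P_x(v_1,\dots,v_1,v_2)/t^k$$
is a regular function on $Z_2$. By $(C_2)$ it is a polynomial $\tau(v_1,v_2)$. Its restriction to $D_2$ has bidegree $(2k-2,2)$, and $D_2\to V^2$ is surjective, so $\tau$ has this bidegree. Setting $t=1$ gives
$$\tau(y-x,\,z-x)=P_x(y,\dots,y,z)\qquad(x,y,z\in\hat X). \tag{2.1.3}$$

Take $z=y$ in (2.1.3). By (1.3.2), $\tau(v,v)=(-1)^kP(v)$.

Next replace $(x,y)$ by $(\lambda x,\lambda y)$ in (2.1.3). This gives
$$\tau(y-x,\,z-\lambda x)=\lambda\,P_x(y,\dots,y,z).$$
At $\lambda=0$ we see that the quadric $\tau(v,\cdot)$ vanishes on $X$ for every $v$. So
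$$\tau(v,w)=\sum_iA_i(v)Q_i(w),\qquad \deg A_i=2k-2 .$$

Finally replace $(x,z)$ by $(\lambda x,\lambda z)$ in (2.1.3). This gives
$$\tau(y-\lambda x,\,z-x)=\lambda^{k-1}P_x(y,\dots,y,z).$$
Fix a general $w\in V$ and put $Y=\{-x:\ x,\,x+w\in\hat X\}$. Since $\hat X^3\to V^2$ is dominant, $\hat X+Y$ is dense in $V$. By lemma 1.6, $\sum_iQ_i(w)A_i$ vanishes to order $k-1$ along $X$. The $Q_i$ are linearly independent, so each $A_i$ lies in $H^0(\mathcal I^{k-1}(2k-2))$.

Since $P=(-1)^k\sum A_iQ_i$, generation follows by induction on $k$.

*Freeness.* Write $Q=(Q_1,\dots,Q_q)$, and write $Q(x,w)$ for its polarization. Suppose that $F(Q)=0$, where $F\ne0$ is a form of minimal degree $k$. For $x\in\hat X$, the coefficient of $\lambda^k$ in $F(Q(x+\lambda w))$ gives
$$F(Q(x,w))=0\qquad\text{for all }w\in V.$$
Take $w=y+\lambda z$ with $y,z\in\hat X$, and use $Q(y-x)=-2Q(x,y)$. By the dominance of $\hat X^3\to V^2$, we get $F(Q(v_1)+\lambda Q(v_2))=0$ identically. The derivative at $\lambda=0$ is
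$$\sum_i(\partial_iF)(Q(v_1))\,Q_i(v_2)=0.$$
So every $\partial_iF$ is a relation, contradicting the minimality of $k$. ∎

**Remark.** In $\mathbb P^{15}$ the bound of theorem C reads $n\ge11$, and it is sharp there. The spinor variety of dimension $10$ is defined by the ten entries of $x_0y-\mathrm{Pf}(M)$ and $My$. Here $M$ is a skew $5\times5$ matrix, $y\in\mathbb C^5$, and $\mathrm{Pf}(M)$ is the vector of signed $4\times4$ Pfaffians. The scalar product of these two vectors is zero, so the ten quadrics are algebraically dependent.

### 2.2 Differentials that do not come from quadrics

For complete intersections, the last assertion of theorem C holds whenever $n>N/2$. Etesse [Et22, Introduction] left open whether the corresponding vanishing holds for all smooth subvarieties in that range. It does not.

**Theorem D.** *There are smooth projectively normal varieties $X^8\subset\mathbb P^{15}$ and $X^{16}\subset\mathbb P^{27}$ that lie on no quadric and satisfy $H^0(X,S^4[\Omega^1_X(1)])\ne0$.*

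*Proof.* Let $U$ be a half-spin representation of $G=\mathrm{Spin}_{12}$, or the $56$-dimensional representation of $G=E_7$. Write $\dim U=6a+8$, so that $a=4$ or $a=8$. We use the following known facts; see [LaMa01, §5].

There is an invariant quartic $P$, and $G$ has four orbits in $\mathbb P^{6a+7}$, with closures
$$Y\subset\Sigma\subset\{P=0\}\subset\mathbb P^{6a+7},\qquad \dim Y=3a+3,\quad\dim\Sigma=5a+4 .$$
The variety $\Sigma$ is the singular locus of the quartic, and $\mathrm{Sec}(Y)=\mathbb P^{6a+7}$. The quadrics through $Y$ cut it out and form an irreducible $G$-module. The cone over $\Sigma$ is $G\cdot U'$, where $U'\subset U$ is an irreducible submodule of dimension $a+4$ for a parabolic subgroup.

The quadrics through $\Sigma$ form a proper submodule of those through $Y$, so there are none. Kempf's theorem [Ke76] states that $G\cdot U'$ is normal and Cohen–Macaulay whenever $U'$ is a completely reducible submodule for a parabolic subgroup. So the cone over $\Sigma$ is Cohen–Macaulay.

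Let $\Lambda\cong\mathbb P^{3a+3}$ be a general linear subspace, of codimension $3a+4$. It misses $Y$, so $X=\Sigma\cap\Lambda$ is smooth and irreducible of dimension $2a$. The equations of $\Lambda$ form a regular sequence in the coordinate ring of $\Sigma$. The quotient is Cohen–Macaulay and generically reduced, so it is the coordinate ring of $X$. Thus $X$ is projectively normal and lies on no quadric of $\Lambda$.

The secant lines of $\Sigma$ through a general point form a family of dimension
$$2(5a+4)+1-(6a+7)=4a+2\ \ge\ 3a+4 .$$
A general $\Lambda$ through that point therefore contains one of them, and so $\mathrm{Sec}(X)=\Lambda$. Since $n>c$, we have $\sigma(D_1)=S$, and the tangent spaces of $X$ also fill $\Lambda$.

The quartic $P|_\Lambda$ is a nonzero element of $H^0(\mathcal I^2(4))$. By the first half of the proof of theorem B, it defines a section of $S^4[\Omega^1_X(1)]$. This section is nonzero because the tangent spaces fill $\Lambda$. ∎

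Both examples have $n=\frac23(N-3)$.
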